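\documentclass[12pt,oneside]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{im}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ES}{\mathcal{S}}
\newcommand{\VW}{\mathcal{V}\circledast\mathcal{W}}
\newcommand{\tE}{\tilde{E}}
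\newcommand{\tF}{\tilde{F}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iso}{\xrightarrow{\sim}}

\begin{document}

\title[Tensor $2$-product for Kac--Moody algebras]{Tensor $2$-Product for
Kac--Moody Algebras: Arbitrary Factors and the Full $2$-Category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McMillan constructed an abelian tensor $2$-product for $\mathfrak{sl}_2$ in
which one factor is the fundamental $2$-representation $\mathcal{L}(1)$, and
he showed that the full $2$-category $\U$ acts on it. We construct a product
$\VW$ of any two $2$-representations, given by algebras and bimodules, of any
symmetrizable Kac--Moody algebra. It is an exact category, and the full $\U$
acts on it with no hypothesis on the factors.

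The product has an abelian model, again given by an algebra and bimodules. In
finite type this holds as soon as $E$ and $F$ are locally nilpotent on $\V$.
In general type it holds under Noetherian and boundedness hypotheses. For
$\V=\mathcal{L}(1)$ we recover McMillan's product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The approach of Crane and Frenkel \cite{CF} to four-dimensional TQFT calls for
a categorical coproduct. In the language of $2$-representations
\cite{CR,Ro,KL3}, the problem is to start from two categories with an action of
the Kac--Moody $2$-category $\U$ and to produce a third that categorifies their
tensor product.

Tensor products of simple modules have been categorified using category
$\mathcal{O}$ \cite{BFK,FKS} and using Webster's algebras \cite{We}, and Losev
and Webster \cite{LW} characterized the resulting categories by axioms. The
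input there is a list of highest weights. Operations that accept
$2$-representations as input have mostly needed homotopical algebra or a
localization. Rouquier has an unpublished construction in an $A_\infty$ setting.
It is described in \cite[\S1]{Mc1}, along with his conjecture that it has an
abelian model. Manion and Rouquier \cite{MR} treat $\mathfrak{gl}(1|1)^+$ with
dg categories, and Aganagic \cite{Ag} describes a coproduct obtained by gluing
Fukaya--Seidel categories. The comultiplications of \cite{BSW1,BWW} require
differences of dots to be invertible. Miemietz and Torzewska \cite{MT} obtain
tensor products from a comonoidal structure on an additive $2$-category, but do
not supply such a structure for $\U$.

The closest earlier work is McMillan's. Let $\g=\mathfrak{sl}_2$, and let $\W$
be a $2$-representation in which $E^n$ is free over $k[x_1,\dots,x_n]$. In
\cite{Mc1} he defines an algebra and a bimodule giving a $2$-representation
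$\mathcal{L}(1)\circledast\W$ of the positive half $\U^+$. In \cite{Mc2} he
proves that the full $\U$ acts on it when $\W$ is an integrable
$2$-representation of $\U$. Ebert and Rouquier \cite{ER} later identified the
product of $\mathcal{L}(1)$ and the regular $2$-representation with one of
Webster's categories. In these results $\g=\mathfrak{sl}_2$ and one factor is
$\mathcal{L}(1)$, and we know of no abelian product operation beyond that case.
This paper removes both restrictions, as well as the freeness hypothesis.

\subsection{Result}

Let $k$ be a field. Let $\V$ and $\W$ be $2$-representations of $\U$ given by
$k$-algebras $A'=\bigoplus_\lambda A'_\lambda$ and $A''=\bigoplus_\mu A''_\mu$,
with bimodules $E_i',F_i'$ and $E_i'',F_i''$ (see \S\ref{ss:reps}). Put
\[
A=A'\otimes_kA'',\qquad A_{\lambda,\mu}=A'_\lambda\otimes_kA''_\mu .
\]
We call $E'=\bigoplus_iE'_i$ \emph{locally nilpotent} if for each $\lambda$ we
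have $E'^nA'_\lambda=0$ for large $n$, and likewise for the other functors.

\begin{thm*}[Main result]
Let $\g$ be any symmetrizable Kac--Moody algebra, and let $\VW$ be the category
of Definition \ref{def:product}.

\smallskip\noindent\textup{(A)} With no further hypothesis:
\begin{itemize}
\item $\VW$ is an exact category, and the full $2$-category $\U$ acts on it by
exact functors $\tE_i$ and $\tF_i$.
\item There is a functor $\Delta:A\text{-}\mathrm{proj}\to\VW$ such that every
object has a finite filtration by objects $\Delta(P)$. There are exact sequences
\begin{gather*}
0\to\Delta(E_i''P)\to\tE_i\Delta(P)\to\Delta(E_i'P)\to0,\\
0\to\Delta(F_i'P)\to\tF_i\Delta(P)\to\Delta(F_i''P)\to0,
\end{gather*}
and $\Delta$ induces an isomorphism $K_0(A\text{-}\mathrm{proj})\iso K_0(\VW)$.
\item If $E_i$ and $F_i$ are locally nilpotent on both factors, then they are
locally nilpotent on the product.
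\end{itemize}

\noindent\textup{(B)} Assume one of the following:
\begin{itemize}
\item[(a)] $\g$ has finite type, and $E'$ and $F'$ are locally nilpotent.
\item[(b)] Each $A_{\lambda,\mu}$ is right Noetherian, and for each
$(\lambda,\mu)$ only finitely many $\alpha\geq0$ have
$A_{\lambda-\alpha,\mu+\alpha}\neq0$.
\end{itemize}
Then $\VW$ has enough projectives, and they form the category
$C\text{-}\mathrm{proj}$ for a $k$-algebra $C$ with enough idempotents. The
functors $\tE_i$ and $\tF_i$ are given by $(C,C)$-bimodules, with $\tF_i$ the
left dual of $\tE_i$. These define an action of $\U$ on
$C\text{-}\mathrm{proj}$ and on the abelian category $C\text{-}\mathrm{Mod}$,
and $K_0(C\text{-}\mathrm{proj})\cong K_0(A\text{-}\mathrm{proj})$.

\smallskip\noindent\textup{(C)} Suppose that $\g=\mathfrak{sl}_2$, that
$\V=\mathcal{L}(1)$, and that $E''^n$ is free over $k[x_1,\dots,x_n]$ for all
$n$. Then, for a suitable projective generator,
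$(C,\tE,\tilde x,\tilde\tau)$ is the $2$-representation constructed in
\cite{Mc1}.
\end{thm*}

The weight algebra $C_\nu$ is unital whenever only finitely many nonzero
$A_{\lambda,\mu}$ have $\lambda+\mu=\nu$. Case (a) allows any $\V$ with
finitely many weights, and it asks nothing of $\W$. So the main theorem of
\cite{Mc2} is a special case of the one above, and for $\V=\mathcal{L}(1)$ an
abelian product exists without freeness or integrability. Case (b) applies, for
instance, to finite-dimensional weight algebras when the weights of $\W$ are
bounded above.

We do not prove that the product is associative. Nor do we compare it with the
derived constructions above or with Webster's algebras.

\subsection{Technique}

In Rouquier's construction an object comes with a morphism between the two
actions of $E$, and the diagonal action is a cone. Here an object comes with an
\emph{extension} of $E''$ by $E'$. We record at once the $A$-modules that should
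underlie all of $X,\tE X,\tE^2X,\dots$, together with their Hecke actions. Then
$\tE$ shifts this list by one place, and the Hecke relations hold by definition.
The work lies in constructing $\tF$ and in proving the inversion relations.

Several ideas come from elsewhere. The sequences in (A) have the shape
prescribed by the axioms of \cite{LW}. Proposition \ref{prop:key} is in the
spirit of the exact sequence of Kang and Kashiwara \cite{KK}. The series $B(u)$
of \S\ref{ss:trace} is the usual generating function for bubbles, used as in
\cite{BSW2}, and Lemma \ref{lem:slide} is a form of the bubble slide. The
projectives are built by the universal extensions of Dlab and Ringel \cite{DR}.

\subsection{Outline summary}
\begin{itemize}
\item \S2 fixes conventions and restates the inversion relations with Laurent
series.
\item \S3 defines $\VW$, the action of $\U^+$, and the objects $\Delta(M)$.
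\item \S4 constructs the right adjoint $\tF_i$.
\item \S5 computes the commutator maps and proves (A).
\item \S6 constructs the projectives and proves (B).
\item \S7 proves (C).
\end{itemize}

\section{Background: $2$-representations of $\U$}

\subsection{Quiver Hecke algebras}

Let $\alpha_i$, for $i$ in a finite set $I$, be the simple roots of $\g$. They
are linearly independent. Write $\lambda_i$ for the value of a weight $\lambda$
on the $i$-th simple coroot, and put $d_{ij}=-(\alpha_j)_i$. We write
$\lambda\leq\mu$ if $\mu-\lambda$ is a sum of simple roots. For a word $\bi$ in
$I$, let $\alpha_\bi$ be the sum of the corresponding simple roots.

Fix the usual homogeneous polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$. Thus
$Q_{ii}=0$, and for $j\neq i$ we have
\[
Q_{ij}(u,v)=c_{ij}u^{d_{ij}}+(\text{lower powers of }u),\qquad c_{ij}\in k^\times.
\]
It is convenient to put $c_{ii}=-1$.

The quiver Hecke algebra $R_n$ \cite{KL1,KL2,Ro} is generated by orthogonal
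idempotents $e(\bi)$, $\bi\in I^n$, with sum $1$, by commuting elements
$x_1,\dots,x_n$ that also commute with the $e(\bi)$, and by
$\tau_1,\dots,\tau_{n-1}$. Distant $\tau_r$ commute, and
$\tau_re(\bi)=e(s_r\bi)\tau_r$. After multiplication on the right by $e(\bi)$,
the remaining relations read
\begin{gather*}
\tau_r\,g-s_r(g)\,\tau_r=\delta_{i_r,i_{r+1}}\frac{g-s_r(g)}{x_r-x_{r+1}}
\quad(g\in k[x_1,\dots,x_n]),\\
\tau_r^2=Q_{i_ri_{r+1}}(x_r,x_{r+1}),\\
\tau_r\tau_{r+1}\tau_r-\tau_{r+1}\tau_r\tau_{r+1}=\delta_{i_r,i_{r+2}}
\frac{Q_{i_ri_{r+1}}(x_r,x_{r+1})-Q_{i_ri_{r+1}}(x_{r+2},x_{r+1})}{x_r-x_{r+2}}.
\end{gather*}
These are invariant under the anti-automorphism fixing the generators. We call
$i_r$ the color of the $r$-th strand, and we write $e(i,*)$ for the sum of the
$e(\bi)$ with $i_1=i$. The block of $R_n$ where $\alpha_\bi=\alpha$ is
$R(\alpha)$.

By the basis theorem, $R_{r+s}$ is free over $R_r\otimes R_s$ on either side,
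with a basis of shuffles. We use three standard consequences. Let $Z$ be an
$R_r\otimes R_s$-module with $r+s=n+1$, and put
$\Ind Z=R_{n+1}\otimes_{R_r\otimes R_s}Z$.
\begin{itemize}
\item[(M1)] As an $R_n\otimes R_1$-module, $\Ind Z$ has the submodule
$R_n\otimes_{R_r\otimes R_{s-1}}Z$, with quotient
$R_n\otimes_{R_{r-1}\otimes R_s}Z$. (A term with a negative index is zero.) The
quotient map sends $w\tau_n\tau_{n-1}\cdots\tau_r\otimes z$ to $w\otimes z$ for
$w\in R_n$, and $R_1$ acts on the quotient through the $r$-th strand of $Z$.
There is a mirror statement for $R_1\otimes R_n$. These are cases of the Mackey
theorem \cite[Prop.~2.18]{KL1}.
\item[(M2)] If $r=1$, the quotient map $\Ind Z\to Z$ induces an isomorphism
$\Ind Z\iso\Hom_{R_n\otimes R_1}(R_{n+1},Z)$. Indeed, its matrix in the shuffle
bases is unitriangular; cf.~\cite[Thm.~2.2]{LV}.
\item[(M3)] Embed $R_{n-1}\subset R_n\subset R_{n+1}$ on the last strands. Then
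$R_{n+1}$ is the direct sum of $R_1\otimes R_n$ and a copy of
$R_n\otimes_{R_{n-1}}R_n$, embedded by $w\otimes w'\mapsto w\tau_1w'$
\cite[\S3]{KK}.
\end{itemize}

\subsection{$2$-Representations and commutator morphisms}\label{ss:reps}

An action of $\U$ on an additive $k$-linear category with a weight decomposition
consists of the following \cite[\S4.1.3]{Ro}. There are functors $E_i$ of weight
$\alpha_i$ with right adjoints $F_i$, units $\eta$ and counits $\eps$. Put
$E=\bigoplus_iE_i$. There are endomorphisms $x$ of $E$ and $\tau$ of $E^2$ that
make $R_n$ act on $E^n$. Here $x_r=E^{n-r}xE^{r-1}$,
$\tau_r=E^{n-r-1}\tau E^{r-1}$, and $e(\bi)$ projects onto
$E_\bi=E_{i_n}\cdots E_{i_1}$. So strand $1$ is applied first. We put
$E^\alpha=\bigoplus_{\alpha_\bi=\alpha}E_\bi$, and likewise for $F$.

Let $\sigma:E_jF_i\to F_iE_j$ be adjoint to $E_j\eps\circ\tau F_i$. The
\emph{inversion relations} require $\sigma$ to be invertible for $j\neq i$. For
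$j=i$ they require the following map $\rho_\lambda$ to be invertible in each
weight $\lambda$:
\begin{align*}
\sigma\oplus\textstyle\bigoplus_{r<\lambda_i}\eps\circ x^rF_i
&:E_iF_i\to F_iE_i\oplus\mathrm{Id}^{\oplus\lambda_i}&&(\lambda_i\geq0),\\
\bigl(\sigma,\textstyle\sum_{r<-\lambda_i}F_ix^r\circ\eta\bigr)
&:E_iF_i\oplus\mathrm{Id}^{\oplus-\lambda_i}\to F_iE_i&&(\lambda_i\leq0).
\end{align*}
We use the following theorem, whose source has the opposite sign for $\tau$.

\begin{thm}[Brundan \cite{Br}]\label{thm:Br}
In every $2$-representation of $\U$, the functor $F_i$ is also left adjoint to
$E_i$.
\end{thm}

A $2$-representation is \emph{given by an algebra} $\bigoplus_\lambda A_\lambda$,
with each $A_\lambda$ unital, if the category is
$\bigoplus_\lambda A_\lambda\text{-Mod}$ and $E_i$ is a bimodule with every
$E_iA_\lambda$ finitely generated and projective on the left. Then $F_i$ is the
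left-dual bimodule. This is the setting of \cite{Mc2}. By Theorem \ref{thm:Br},
$E_i$ and $F_i$ are finitely generated and projective on both sides in each
weight. So they are exact, they commute with sums and products, and they
preserve finitely generated projectives.

\subsection{Laurent series}

For a module $M$, write an element of $M((u^{-1}))$ as
$h=\sum_rh_ru^r=h_++h_-$, where $h_+$ is the polynomial part. Put
\[
\Res h=h_{-1},\qquad M_{<m}=u^{m-1}M[[u^{-1}]],\qquad M^\vee=M_{<0}.
\]
Make $M^\vee$ a $k[x]$-module by $x\cdot f=(uf)_-$. The exact functor
$M\mapsto M^\vee$ is right adjoint to forgetting $x$, with counit $\Res$. The
$k[x]$-linear map corresponding to $t:K\to M$ is $\hat t=t\circ(u-x)^{-1}$.

Fix $i$, and let $M$ be a module of weight $\lambda$ in a $2$-representation.
Define
\[
\eta[h]=\sum_{r\geq0}F_ix^r\circ\eta(h_r),\qquad
\gamma(h)=(\eta[h],h_-)\in F_iE_iM\oplus M^\vee.
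\]
Then $\rho_\lambda$ is invertible on $M$ if and only if the map
\begin{equation}\label{eq:Xi}
\begin{aligned}
\Xi:E_iF_iM\oplus M_{<-\lambda_i}&\to F_iE_iM\oplus M^\vee,\\
(z,h)&\mapsto(\sigma z,\hat\eps z)-\gamma(h)
\end{aligned}
\end{equation}
is bijective. To see this, cancel $M_{<-\lambda_i}\cap M^\vee$ from both sides.
What remains is $\rho_\lambda$, up to a sign on some summands.

\subsection{Conventions}

From now on, ``module'' means $A$-module. A module is the direct sum of its
components of \emph{biweight} $(\lambda,\mu)$. We call $\lambda$, $\mu$ and
$\lambda+\mu$ the first, second and total weights. The two actions of $\U$ on
modules commute, and we suppress the canonical isomorphisms such as
$E'E''=E''E'$. Primes on $\eta,\eps,\sigma,\gamma,\Xi$ indicate the action in
use. The morphism adjoint to $\varphi$ is written $\varphi^\natural$.

We will often use that a pair of exact adjoint functors between abelian
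categories gives adjunction isomorphisms on all $\Ext$ groups.

\section{Product category}

\subsection{Towers}

\begin{defn}
A \emph{sequence} is a family $N=(N_n)_{n\geq0}$ in which $N_n$ is an
$A\otimes R_n$-module. A \emph{tower} is a sequence together with $A$-linear
maps
\[
\iota:E'N_n\to N_{n+1},\qquad p:N_{n+1}\to E''N_n
\]
that satisfy the following conditions.
\begin{itemize}
\item[(T1)] $\iota$ and $p$ are $R_n\otimes R_1$-linear, where $R_1$ acts on
$E'$ and on $E''$ through the colors and $x$.
\item[(T2)] The map $\iota\circ E'\iota:E'^2N_n\to N_{n+2}$ intertwines $\tau$
with $\tau_{n+1}$. The map $E''p\circ p:N_{n+2}\to E''^2N_n$ intertwines
$\tau_{n+1}$ with $\tau$.
\item[(T3)] $p\iota=0$, and $p\,\tau_{n+1}\,\iota=E''\iota\circ E'p$ as maps
$E'N_{n+1}\to E''N_{n+1}$.
\end{itemize}
A tower is \emph{exact} if $0\to E'N_n\to N_{n+1}\to E''N_n\to0$ is exact for
every $n$.
\end{defn}

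Let $\T$ be the category of towers and $\T^0$ the category of sequences. Let
$\T^+$ be the category of sequences with only $\iota$, subject to its part of
(T1) and (T2). Define $\T^-$ in the same way using $p$. All four categories are
abelian, with kernels and cokernels taken degree by degree. An unadorned $\Ext$
is taken in $\T$.

\begin{defn}\label{def:product}
Let $\ES\subset\T$ be the full subcategory of exact towers $X$ such that $X_0$
has finitely many biweights. Let $\VW\subset\ES$ be the full subcategory where
$X_0$ is finitely generated and projective.
\end{defn}

Both categories are closed under extensions in $\T$, so they are exact
categories. The category $\ES$ is also closed under kernels of epimorphisms and
cokernels of monomorphisms. By induction on the degree, a morphism in $\ES$ is
injective, or surjective, as soon as it is so in degree $0$.

For a weight $\nu$, the components of the $e(\bi)N_n$ of total weight
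$\nu+\alpha_\bi$ form a direct summand of $N$. This gives the weight
decomposition of all these categories.

Define exact functors $\tE_i$ on $\T$ and on $\T^+$ by
\[
(\tE_iN)_n=e(i,*)N_{n+1},
\]
where $R_n$ acts on the last $n$ strands and $\iota$, $p$ are inherited from
$N$. They preserve $\ES$ and $\VW$. By (T1), the operators $\tilde x=x_1$ and
$\tilde\tau=\tau_1$ are endomorphisms of $\tE$ and $\tE^2$. They satisfy the
quiver Hecke relations because each $N_n$ is an $R_n$-module.

\subsection{Free towers}

For a sequence $K$, put
\[
\Fr(K)_n=\bigoplus_{r+s=n}R_n\otimes_{R_r\otimes R_s}E'^sK_r.
\]
Let $\iota$ be induced by $R_n\subset R_{n+1}$ and
$E'(E'^sK_r)=E'^{s+1}K_r$. The summands with $s=0$ form a copy of $K$.

\begin{lem}\label{lem:free}\leavevmode
\begin{enumerate}
\item $\Fr$ is an exact left adjoint of the forgetful functor $\T^+\to\T^0$.
\item The forgetful functor $\T\to\T^-$ has an exact left adjoint $J$, and
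$JK=\Fr(K)$ in $\T^+$. If $p$ is bijective on $K$, then $JK$ is an exact tower.
\item The forgetful functor $\T\to\T^+$ has an exact right adjoint $J'$, with
\[
(J'Z)_n=\bigoplus_{r+s=n}\Hom_{R_r\otimes R_s}(R_n,E''^sZ_r).
\]
The counit $\pr$ is the projection to $s=0$. If $\iota$ is bijective on $Z$,
then $J'Z$ is an exact tower.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $N\in\T^+$, the iterate $E'^sN_r\to N_{r+s}$ of $\iota$ is
$R_r\otimes R_s$-linear by (T1) and (T2). This gives the adjunction. Exactness
holds because $E'$ is exact and $R_n$ is free over $R_r\otimes R_s$.

(2) Let $K\in\T^-$, with structure map $p_K$. By (M1), $\iota$ is injective on
$\Fr(K)$, and its cokernel in degree $n+1$ is
$\bigoplus R_n\otimes_{R_{r-1}\otimes R_s}E'^sK_r$. Applying $p_K$ to this
cokernel gives an $R_n\otimes R_1$-linear map $p:\Fr(K)_{n+1}\to E''\Fr(K)_n$
with
\begin{equation}\label{eq:p}
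p\iota=0,\qquad p(w\tau_n\cdots\tau_r\otimes z)=w\otimes E'^sp_K(z)
\quad(w\in R_n).
\end{equation}
If $p_K$ is bijective, then $p$ is a cokernel of $\iota$.

Consider the second identity in (T3). Both sides vanish on $E'(\im\iota)$, by
(T2) for $\iota$. They agree on $E'$ of the elements
$w\tau_n\cdots\tau_r\otimes z$ by \eqref{eq:p}, since $\tau_{n+1}$ commutes
with $w$. So (T3) holds.

The shuffle basis shows that
\begin{equation}\label{eq:span}
\Fr(K)_n=K_n+\sum_{c=1}^n\tau_c\tau_{c+1}\cdots\tau_{n-1}(\im\iota).
\end{equation}
Write $p^2=E''p\circ p$, and consider the $R_n$-linear map
$\delta_n=p^2\tau_{n+1}-\tau p^2$ on $\Fr(K)_{n+2}$. It vanishes on $K_{n+2}$.
By (T3), $p^2$ kills $\im\iota$ and $\tau_{n+1}(\im\iota)$. Polynomials preserve
$\im\iota$, so $\delta_n$ also kills these two submodules. Using (T3) twice, we
get $p^2\tau_n\tau_{n+1}\iota=E''^2\iota\circ E'p^2$. The error term in the
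braid relation is a polynomial, so it follows that
\[
\delta_n\,\tau_n\tau_{n+1}\,\iota=E''^2\iota\circ E'\delta_{n-1}.
\]
By \eqref{eq:span} and induction, $\delta_n=0$. Hence $\Fr(K)$ is a tower.

Finally, let $N$ be a tower, and let $\Fr(K)\to N$ be a morphism in $\T^+$ that
commutes with $p$ on $K$. By \eqref{eq:span}, (T1), (T3) and induction on the
degree, it commutes with $p$ everywhere. This gives the adjunction.

(3) The proofs of (1) and (2) use only finite direct sums and the exactness of
two commuting functors with quiver Hecke actions. Apply them in the opposite of
the category of modules, exchanging $E'$ with $E''$ and $\iota$ with $p$. The
axioms (T1)--(T3) are invariant under this exchange.
\end{proof}

\subsection{Standard objects}

For a module $M$, define $\bE'M\in\T^+$ and $\bE''M\in\T^-$ by
$(\bE'M)_n=E'^nM$ and $(\bE''M)_n=E''^nM$, with identity structure maps. The
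functor $\bE'$ is left adjoint to $Z\mapsto Z_0$, and
$\tE_j\bE'M=\bE'E_j'M$.

\begin{defn}
For a module $M$ with finitely many biweights, put $\Delta(M)=J\bE''M$.
\end{defn}

The functor $\Delta$ is exact and takes values in $\ES$. We have
$\Delta(M)_0=M$ and $\Delta(M)_1=E'M\oplus E''M$.

\begin{lem}\label{lem:standard}\leavevmode
\begin{enumerate}
\item Let $X\in\ES$. Let $\mu$ be maximal among the second weights of $X_0$, and
let $M\subset X_0$ be the corresponding component. Then the inclusion extends to
a monomorphism $\Delta(M)\to X$. Hence $X$ has a finite filtration whose
quotients are $\Delta$ of the biweight components of $X_0$.
\item $\Delta(M)\cong J'\bE'M$, and $\pr:\Delta(M)\to\bE'M$ is the projection to
the summands of $\Fr(\bE''M)$ with $r=0$.
\item Restriction to $\bE''L\subset\Delta(L)$, followed by $\pr$, gives
\begin{equation}\label{eq:ext}
\Ext^\ell(\Delta(L),\Delta(M))\iso
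\prod_{\alpha\geq0}\Ext^\ell_{A\otimes R(\alpha)}(E''^\alpha L,E'^\alpha M).
\end{equation}
If $L$ has biweight $(\lambda,\mu)$, the factor $\alpha$ involves only the
component of $M$ of biweight $(\lambda-\alpha,\mu+\alpha)$.
\item There is an exact sequence
\begin{equation}\label{eq:Eseq}
0\to\Delta(E_j''M)\to\tE_j\Delta(M)\to\Delta(E_j'M)\to0
\end{equation}
in which the second map is adjoint to $\tE_j(\pr)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By exactness, every second weight of $e(\bi)X_n$ has the form $\mu'+\beta$,
where $\mu'$ is a second weight of $X_0$ and $0\leq\beta\leq\alpha_\bi$. The
functor $E'$ preserves second weights. Since $\mu$ is maximal, $E'e(\bi)X_n$ has
no component of second weight $\mu+\alpha_\bi+\alpha_i$ for any $i$. So the
components of the $e(\bi)X_n$ of second weight $\mu+\alpha_\bi$ form a subobject
of $X$ in $\T^-$ on which $p$ is bijective. This subobject is $\bE''M$. The
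adjoint map $\Delta(M)\to X$ is injective in degree $0$, hence injective.

(2) We may assume that $M$ has a single biweight. Apply (1) to the exact tower
$J'\bE'M$, whose degree $0$ part is $M$. The map $\pr$ is the identity on the
summands with $r=0$, and it kills the others because of their second weights.

(3) Use (2) and the adjunctions (3) and (1) of Lemma \ref{lem:free}.

(4) Again let $M$ have a single biweight. In degree $0$, the adjoint of
$\tE_j(\pr)$ is the projection $E'_jM\oplus E''_jM\to E_j'M$. So this map is
surjective, and its kernel is $\Delta(E_j''M)$ by (1).
\end{proof}

\section{Adjunction}

We fix $i\in I$ throughout this section.

\subsection{An adjoint on $\T^+$}

\begin{lem}\label{lem:boson}
The functor $\tE_i$ on $\T^+$ has an exact right adjoint $\bF_i$. We have
$(\bF_iZ)_0=F_i'Z_0$, and the following map is an isomorphism:
\begin{equation}\label{eq:boson}
(\sigma,\hat\eps):\tE_j\bF_iZ\to\bF_i\tE_jZ\oplus\delta_{ij}Z^\vee.
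\end{equation}
\end{lem}

\begin{proof}
The category $\T^+$ is cocomplete, and the objects
$\Fr(A_{\lambda,\mu}\otimes R_n)$ are small projective generators. The functor
$\tE_i$ preserves colimits, so $\bF_i$ exists. The formula in degree $0$ follows
from $\tE_i\bE'=\bE'E_i'$ by taking right adjoints.

The functor $\tE_j$ also has a left adjoint $F_j^\flat$. It is zero in degree
$0$, and
\[
(F_j^\flat N)_{n+1}=R_{n+1}e(j,*)\otimes_{R_n}N_n,\qquad
\iota(w\otimes z)=w\otimes\iota z,
\]
where $R_n$ acts on the last $n$ strands. Consider the map
\[
F_j^\flat\tE_i\oplus\delta_{ij}\,k[x]\otimes\mathrm{Id}\to\tE_iF_j^\flat
\]
whose components are the mate of $\tilde\tau$ and the unit followed by
$\tilde x^r$, for $r\geq0$. By (M3) it is an isomorphism. Passing to right
adjoints gives \eqref{eq:boson}. That isomorphism expresses $(\bF_iZ)_{n+1}$ in
terms of the $(\bF_i\tE_jZ)_n$ and $Z_n^\vee$, so $\bF_i$ is exact by induction
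on $n$.
\end{proof}

Let $M$ be a module of biweight $(\lambda,\mu)$, and put $Z(M)=\bF_i\bE'M$. By
the lemma,
\[
Z(M)_0=F_i'M,\qquad e(j)Z(M)_1=F_i'E_j'M\oplus\delta_{ij}M^\vee.
\]
Let $\varphi:\tE_iY\to\bE'M$ be a morphism in $\T^+$. Its components
$\varphi_n:e(i,*)Y_{n+1}\to E'^nM$ intertwine $x_{r+1}$ with $x_r$ and
$\tau_{r+1}$ with $\tau_r$. Define
\[
\varphi^j=\tE_j\varphi\circ\tilde\tau:\tE_i\tE_jY\to\bE'E_j'M,
\qquad\text{so that}\quad\varphi^j_n=\varphi_{n+1}\tau_1.
\]
Then $(\varphi^j)^\natural=\sigma\circ\tE_j\varphi^\natural$. Hence the first
two components of $\varphi^\natural:Y\to Z(M)$ are
$\varphi^\natural_0=(\varphi_0\iota)^\natural$ and
$\varphi_1^\natural=(a_\varphi,f_\varphi)$, where
\begin{equation}\label{eq:af}
a_\varphi=(\varphi_1\tau_1\iota)^\natural,\qquad
f_\varphi=\varphi_0\,(u-x_1)^{-1}.
\end{equation}

Take $\varphi$ to be the counit. Then (T2) shows that
$\iota:E'F_i'M\to Z(M)_1$ equals $(\sigma',\hat\eps')$. The relation
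$\tau_1x_1=x_2\tau_1+1$ shows that $x$ acts on $e(i)Z(M)_1$ by
\[
x\cdot(a,f)=\bigl(F_i'x(a)+\eta'(\Res f),\,(uf)_-\bigr).
\]
In particular, $x\cdot\gamma'(h)=\gamma'(uh)$.

\subsection{The trace}\label{ss:trace}

Let $H(M)$ be the cokernel of the canonical map $\bE'F_i'M\to Z(M)$. Then
$H(M)_0=0$. For $j\neq i$ we have $e(j)H(M)_1=0$, because $\sigma'$ is
invertible. The bijectivity of \eqref{eq:Xi} for $\V$ says that
\[
e(i)Z(M)_1=\im\iota\oplus\gamma'(M_{<-\lambda_i}),
\]
with $\iota$ and $\gamma'$ injective on these summands. Define
$t:e(i)Z(M)_1\to M$ by $t\iota=0$ and
\[
t\gamma'(h)=\Res(u^{\lambda_i}h)\qquad(h\in M_{<-\lambda_i}).
\]
Define a series $B=\sum_sB_su^s$ of endomorphisms of $M$ by
$B_s(m)=t\gamma'(mu^{-s-1})$. Then $B=u^{\lambda_i}+(\text{lower terms})$, and
$t\gamma'(h)=\Res(Bh)$ for every $h\in M((u^{-1}))$. Consequently
\begin{equation}\label{eq:t}
t(a,f)=t(a,0)+\Res(Bf),\qquad\hat t\,\gamma'(h)=(Bh)_-.
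\end{equation}
Multiplication by $B$ is a bijection $M_{<-\lambda_i}\to M^\vee$. So $\hat t$
induces an isomorphism of $k[x]$-modules $H(M)_1\iso M^\vee$, which we treat as
an identification. Both $t$ and $B$ are natural in $M$. They are built from $\V$
alone, so they commute with $E''$.

For $\varphi:\tE_iY\to\bE'M$, put
$t(\varphi)=t(a_\varphi,f_\varphi):e(i)Y_1\to M$.

\begin{lem}\label{lem:slide}
We have $t(\varphi^j)\circ\tau_1\iota=c_{ij}\,E_j't(\varphi)$ as maps
$E_j'e(i)Y_1\to E_j'M$.
\end{lem}

\begin{proof}
By naturality we may assume that $Y=Z(M)$ and that $\varphi$ is the counit. The
morphism $\tE_jY\to H(E_j'M)$ induced by $(\varphi^j)^\natural$ kills
$\im\iota\subset(\tE_jY)_1$, because its target is zero in degree $0$. Modulo
this image, the map $\tau_1\iota:E_j'e(i)Y_1\to(\tE_jY)_1$ intertwines $x_1$
with $x_2$, and by (T2) it kills $E_j'(\im\iota)$. Therefore
\[
\hat t\circ(\varphi^j)_1^\natural\circ\tau_1\iota=\theta\circ E_j'\hat t
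\]
for some $k[x]$-linear endomorphism $\theta$ of $(E_j'M)^\vee$. We must show
that $\theta=c_{ij}$.

Let $d=\max(0,d_{ij})$, and let
$K=\{(0,f):f\in M_{<-d}\}\subset e(i)Y_1$. By \eqref{eq:af},
\begin{equation}\label{eq:K}
\varphi_1\tau_1\iota=0\ \text{ on }E_i'K,\qquad
\varphi_0x_1^r=0\ \text{ on }K\text{ for }r<d.
\end{equation}
Let $(a',f')$ be the restriction of $(\varphi^j)_1^\natural\circ\tau_1\iota$ to
$E_j'K$.

The map $a'$ is adjoint to
$\varphi_2\tau_1\tau_2\tau_1\circ\iota\circ E'\iota$ on $E_i'E_j'K$, where the
strands have colors $(i,j,i)$. Apply the braid relation. The main term is
\[
\varphi_2\tau_2\tau_1\tau_2\circ\iota\circ E'\iota
=\tau\circ E_j'(\varphi_1\tau_1\iota)\circ\tau,
\]
and the error term is a polynomial of degree less than $d$ in $x_1$. Both vanish
by \eqref{eq:K}. So $a'=0$.

Put $g_r=(u-x_r)^{-1}$. Then $f'=\varphi_1\tau_1g_2\tau_1\iota$, where the
strands have colors $(i,j)$. The Hecke relations give
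\[
\tau_1g_2\tau_1=
\begin{cases}
Q_{ij}(x_1,x_2)\,g_1&(j\neq i),\\
-g_2\tau_1g_2-g_1g_2^2&(j=i).
\end{cases}
\]
By \eqref{eq:K}, the term $g_2\tau_1g_2$ contributes nothing. Hence $f'=qf$,
where $q=Q_{ij}(u,x)$ for $j\neq i$ and $q=-(u-x)^{-2}$ for $j=i$. Here $x$ is
the dot on $E_j'$. In both cases $q=c_{ij}u^{d_{ij}}+(\text{lower terms})$.

Let $B'$ be the series $B$ for the module $E_j'M$. Its leading term is
$u^{\lambda_i-d_{ij}}$. Write $B$ also for $E_j'B$. By \eqref{eq:t}, we have
shown that
\[
\theta\bigl((Bh)_-\bigr)=(B'qh)_-
\]
for $h\in(E_j'M)_{<-d}$. Since $\theta$ is $k[x]$-linear, this holds for every
Laurent series $h$. Thus $\theta(h_-)=(Sh)_-$ for all $h$, where
$S=B'qB^{-1}=c_{ij}+O(u^{-1})$. Taking $h$ constant gives $S_-=0$. So $S=c_{ij}$
and $\theta=c_{ij}$.
\end{proof}

Regard $M^\vee$ as a sequence concentrated in degree $1$ and color $i$.

\begin{prop}\label{prop:key}
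The map $\bE'F_i'M\to Z(M)$ is injective, and the canonical map
$\Fr(M^\vee)\to H(M)$ is an isomorphism.
\end{prop}

\begin{proof}
We prove both statements in degree $n$, for all $M$, by induction on $n$. They
are clear for $n=0$. Assume them in degree $n$, and apply $\tE_j$. By
\eqref{eq:boson}, the first map becomes the composite
\[
\bE'E_j'F_i'M\to\bE'F_i'E_j'M\oplus\delta_{ij}\bE'(M^\vee)
\to Z(E_j'M)\oplus\delta_{ij}\bE'(M^\vee).
\]
The first arrow is $\bE'(\iota)$. It is injective, with cokernel
$\delta_{ij}\bE'(M^\vee)$. The second arrow has cokernel $H(E_j'M)$, and it is
injective in degree $n$ by induction. This proves the injectivity in degree
$n+1$. It also shows that the bottom row below is exact in degree $n$:
\[
\begin{array}{ccccccccc}
0&\to&\delta_{ij}\bE'(M^\vee)&\to&\tE_j\Fr(M^\vee)&\to&\Fr((E_j'M)^\vee)&\to&0\\
&&\Vert&&\downarrow&&\downarrow\\
0&\to&\delta_{ij}\bE'(M^\vee)&\to&\tE_jH(M)&\to&H(E_j'M)&\to&0.
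\end{array}
\]
The top row is exact by the mirror form of (M1), and the generators of its last
term are the images of $\tau_1\iota(E_j'M^\vee)$. By Lemma \ref{lem:slide}, the
right vertical map is $c_{ij}$ times the canonical one. It is bijective in
degree $n$ by induction, and so the middle map is too.
\end{proof}

\subsection{The functor $\tF_i$}

\begin{prop}\label{prop:F}
The functor $\tE_i$ on $\ES$ has an exact right adjoint $\tF_i$, and
$\Ext^\ell(Y,\tF_iX)\cong\Ext^\ell(\tE_iY,X)$ for all $X,Y\in\ES$ and all
$\ell$. For $M$ of a single biweight, there is an exact sequence
\begin{equation}\label{eq:Fseq}
0\to\Delta(F_i'M)\to\tF_i\Delta(M)\to\Delta(F_i''M)\to0.
\end{equation}
Given $\varphi:\tE_iY\to\Delta(M)$, put $\bar\varphi=\pr\circ\varphi$. Let
$(\psi',\psi''):Y_0\to F_i'M\oplus F_i''M$ be the degree $0$ part of the adjoint
of $\varphi$. Then
\begin{equation}\label{eq:adj}
\psi'=(\bar\varphi_0\iota)^\natural,\qquad
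\eps''\circ E_i''\psi''\circ p=t(\bar\varphi).
\end{equation}
\end{prop}

Since $p$ is surjective, the second equation determines $\psi''$.

\begin{proof}
Call a morphism $\tE_iG\to X$ in $\ES$ \emph{universal} if it induces bijections
$\Ext^\ell(Y,G)\to\Ext^\ell(\tE_iY,X)$ for all $Y\in\ES$ and all $\ell$. We
first construct a universal morphism for $X=\Delta(M)$.

The $k[x]$-linear map $\hat\eps'':E_i''F_i''M\to M^\vee$, extended by zero, is a
morphism of sequences $\bE''F_i''M\to M^\vee$. Applying $\Fr$ gives a morphism
$g:\Delta(F_i''M)\to H(M)$ in $\T^+$. We claim that its adjoint
$\Delta(F_i''M)\to J'H(M)$ induces bijections on $\Ext^\ell(Y,-)$ for all
$Y\in\ES$.

By Lemma \ref{lem:standard}(1) and the five lemma, we may take $Y=\Delta(L)$.
Lemma \ref{lem:free}, Proposition \ref{prop:key} and (M2) give
\begin{align*}
\Ext^\ell(\Delta(L),J'H(M))
&=\prod_{n\geq0}\Ext^\ell_{A\otimes R_{n+1}}(E''^{n+1}L,H(M)_{n+1})\\
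&=\prod_{n\geq0}\Ext^\ell_{A\otimes R_n}(E_i''E''^nL,E'^nM).
\end{align*}
The second identification is composition with the map
$H(M)_{n+1}\to E'^nM$ given by the quotient map of (M1) followed by $\Res$. By
\eqref{eq:p}, the composite of $g_{n+1}$ with this map is
$\eps''\circ E_i''(\pr)\circ p$.

Now take a class $\xi\in\Ext^\ell(\Delta(L),\Delta(F_i''M))$. By \eqref{eq:ext}
it corresponds to a family of classes
$\xi_n\in\Ext^\ell_{A\otimes R_n}(E''^nL,E'^nF_i''M)$. The map $p$ is a natural
transformation between exact functors on $\T$, so it commutes with $\xi$. It is
also the identity on $\bE''L$. Hence the image of $\xi$ is the family
$\eps''\circ E_i''(\xi_n)$. This is the adjunction isomorphism for
$(E_i'',F_i'')$, and the claim follows.

Apply $J'$ to Proposition \ref{prop:key}, and define $G$ by pulling back:
\begin{equation}\label{eq:G}
\begin{array}{ccccccccc}
0&\to&\Delta(F_i'M)&\to&G&\to&\Delta(F_i''M)&\to&0\\
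&&\Vert&&\downarrow&&\downarrow\\
0&\to&\Delta(F_i'M)&\to&J'Z(M)&\to&J'H(M)&\to&0.
\end{array}
\end{equation}
Then $G\in\ES$. For $Y\in\ES$, the claim and the five lemma give
\begin{align*}
\Ext^\ell(Y,G)&\iso\Ext^\ell(Y,J'Z(M))=\Ext^\ell_{\T^+}(Y,\bF_i\bE'M)\\
&=\Ext^\ell_{\T^+}(\tE_iY,\bE'M)=\Ext^\ell(\tE_iY,\Delta(M)).
\end{align*}
So the image $\tilde\eps:\tE_iG\to\Delta(M)$ of $\mathrm{id}_G$ is universal.

If $\psi:Y\to G$ corresponds to $\varphi$, then the composite $Y\to G\to Z(M)$
is $\bar\varphi^\natural$. In degree $0$ this gives the first equation of
\eqref{eq:adj}. In degree $1$, the commutativity of \eqref{eq:G} gives the
second.

Finally, let $0\to X'\to X\to X''\to0$ be exact in $\ES$, and suppose that
$\tE_iG'\to X'$ and $\tE_iG''\to X''$ are universal. The class of the sequence
pulls back to an element of $\Ext^1(\tE_iG'',X')=\Ext^1(G'',G')$. This gives an
extension $0\to G'\to G\to G''\to0$ and a compatible morphism $\tE_iG\to X$,
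which is universal by the five lemma. By Lemma \ref{lem:standard}(1), every
$X\in\ES$ therefore receives a universal morphism. So $\tF_i$ exists, and the
same argument shows that it is exact.
\end{proof}

By \eqref{eq:Fseq} and exactness, $\tF_i$ preserves $\VW$.

\section{Isomorphisms $\tilde\rho_\nu$}

\subsection{Maps $\tilde\rho_\nu$: formulas}

Fix $i,j\in I$ and a module $M$ of biweight $(\lambda,\mu)$. Put
\[
\nu=\lambda+\mu,\qquad X=\Delta(M),\qquad G=\tF_iX,\qquad
\bar\eps=\pr\circ\tilde\eps.
\]
Let $\pi'$ and $\pi''$ be the projections of $G_0=F_i'M\oplus F_i''M$. Define
three maps on $G_1$ by
\[
a=a_{\bar\eps},\qquad f=f_{\bar\eps},\qquad b=E''\pi''\circ p.
\]
Note that $f$ is the degree $0$ part of $\tilde\eps\,(u-\tilde x)^{-1}$. By
\eqref{eq:adj} for $\varphi=\tilde\eps$, we have
\begin{equation}\label{eq:counit}
\pi'=(\tilde\eps_0\iota)^\natural,\qquad t(a,f)=\eps''b\ \text{ on }e(i)G_1.
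\end{equation}
Let $G^\circ$ be the component of $e(i)G_1$ of biweight $(\lambda,\mu)$. Reading
\eqref{eq:G} in this degree, color and biweight gives
\begin{equation}\label{eq:Gcirc}
G^\circ\iso\bigl\{(a,f,b)\in F_i'E_i'M\oplus M^\vee\oplus E_i''F_i''M:
\ \hat t(a,f)=\hat\eps''(b)\bigr\}.
\end{equation}

In degree $0$, the source $e(j)G_1$ and the target $D=(\tF_i\tE_jX)_0$ of
$\tilde\sigma$ lie in exact sequences
\begin{gather*}
0\to E_j'F_i'M\oplus E_j'F_i''M\xrightarrow{\iota}e(j)G_1\xrightarrow{p}
E_j''F_i'M\oplus E_j''F_i''M\to0,\\
0\to F_i'E_j''M\oplus F_i''E_j''M\to D\to F_i'E_j'M\oplus F_i''E_j'M\to0.
\end{gather*}
The second comes from \eqref{eq:Eseq} and \eqref{eq:Fseq}. In each sequence the
four terms have distinct biweights if $j\neq i$. If $j=i$, then the two unmixed
terms share the biweight $(\lambda,\mu)$.

Let $m=\max(0,-\nu_i)$ if $j=i$, and let $m=0$ otherwise. Put
$\Omega=\tE_jG\oplus X^{\oplus m}$. Write an element of $\Omega_0$ as $(z,q)$,
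where $z\in e(j)G_1$ and $q\in M[u]$ has degree less than $m$. Define
\[
\omega=\Bigl(\tilde\sigma,\sum_{r<m}\tF_i\tilde x^r\circ\tilde\eta\Bigr):
\Omega\to\tF_i\tE_jX.
\]
It is adjoint to
$\varphi=(\tE_j\tilde\eps\circ\tilde\tau,\sum_{r<m}\tilde x^r):
\tE_i\Omega\to\tE_jX$.

\begin{prop}\label{prop:formulas}\leavevmode
\begin{enumerate}
\item The image of $\omega_0(z,q)$ in $F_i'E_j'M$ is $a(z)+\eta'[q]$.
\item In biweight $(\lambda+\alpha_j,\mu-\alpha_i)$, the map $\omega_0$ is
$c_{ij}$ times the identity of $E_j'F_i''M$.
\item In biweight $(\lambda-\alpha_i,\mu+\alpha_j)$, the map $\omega_0$ is the
identity of $E_j''F_i'M$.
\item If $(z,q)$ has biweight $(\lambda,\mu+\alpha_j-\alpha_i)$ and
$a(z)+\eta'[q]=0$, then
\[
\omega_0(z,q)=\sigma''b(z)-\delta_{ij}\,\eta''\bigl[B\cdot(f(z)-q)\bigr]
\in F_i''E_j''M.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Parts (1) and (2).} Apply \eqref{eq:adj} to the composite of $\varphi$
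with $\tE_jX\to\Delta(E_j'M)$. On $\tE_jG$, the corresponding morphism to
$\bE'E_j'M$ is $\bar\eps^j$. On the $r$-th copy of $X$ it is $x^r\circ\pr$ in
degree $0$. So the formula for $\psi'$ gives (1).

On $\tE_jG$ we also have $\eps''\circ E_i''\psi''\circ p=t(\bar\eps^j)$.
Precompose with $\tau_1\iota$. By (T3), Lemma \ref{lem:slide} and
\eqref{eq:counit},
\[
\eps''\circ E_i''(\psi''\iota)\circ E_j'p
=c_{ij}\,E_j'(\eps''b)
=c_{ij}\,\eps''\circ E_i''E_j'\pi''\circ E_j'p.
\]
Hence $\psi''\iota=c_{ij}E_j'\pi''$, which is (2).

\emph{Parts (3) and (4): reduction to a subobject.} Let $L$ be the component of
$\Omega_0$ of second weight $\mu+\alpha_j$. Let $K$ be the set of elements
considered in (4). The weight $\mu+\alpha_j$ is the largest second weight of
$\Omega_0$, and $\mu+\alpha_j-\alpha_i$ is maximal among the others. Applying
Lemma \ref{lem:standard}(1) twice gives a subobject $Y\subset\Omega$ that is an
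extension of $\Delta(K)$ by $\Delta(L)$.

The composite $Y\to\tF_i\Delta(E_j'M)$ is zero. Indeed, its target is filtered
by standard objects of second weights $\mu$ and $\mu-\alpha_i$. By
\eqref{eq:ext}, the only possible contribution is a map
$\Delta(K)\to\Delta(F_i'E_i'M)$ when $j=i$. Such a map is determined in degree
$0$, where it vanishes by (1).

So $\varphi$ maps $\tE_iY$ into $\Delta(E_j''M)\subset\tE_jX$, and we can apply
\eqref{eq:adj} to this restriction. The projection
$\Delta(E_j''M)\to\bE'E_j''M$ is $p$ in degree $0$. In degree $1$ it is the
restriction of $E''(\pr)\circ p\tau_1:X_2\to E''E'M$. Indeed, this map is the
identity on $\iota(E'E_j''M)$ by (T3), and it kills $E''E_j''M$ because of
second weights. Thus
\[
\bar\varphi_0=p\varphi_0,\qquad
\bar\varphi_1=E''(\pr)\circ p\tau_1\varphi_1.
\]
The right sides are defined on all of $\tE_i\Omega$. We evaluate
\eqref{eq:af} and \eqref{eq:adj} with them on each summand of $\Omega$, and then
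restrict to $Y$.

\emph{The summand $\tE_jG$.} We number strands as in $G$, so that
$\varphi_n=\tilde\eps_{n+1}\tau_1$. Then
\[
\bar\varphi_0=E''\tilde\eps_0\circ p\tau_1,\qquad
\bar\varphi_1=E''\bar\eps_1\circ p\tau_2\tau_1.
\]
By (T3), $\bar\varphi_0\iota=E''(\tilde\eps_0\iota)\circ E'p$. So
$\psi'=E_j''\pi'\circ p$ by \eqref{eq:counit}, which is (3).

The map $a_{\bar\varphi}$ is adjoint to $\bar\varphi_1\tau_2\iota$, where the
strands have colors $(j,i,i)$. For these colors the braid relation has no error
term. Using (T3), we get
\[
\bar\varphi_1\tau_2\iota
=E''\bar\eps_1\circ p\,\tau_1\tau_2\tau_1\,\iota
=E''(\bar\eps_1\tau_1\iota)\circ E'(p\tau_1).
\]
So $a_{\bar\varphi}=E_j''a\circ p\tau_1$. With $g_r=(u-x_r)^{-1}$, we have
$\tau_1g_2=g_1\tau_1-\delta_{ij}g_1g_2$, and therefore
\[
f_{\bar\varphi}=\bar\varphi_0g_2
=E_j''f\circ p\tau_1-\delta_{ij}(u-x'')^{-1}E_i''f\circ p.
\]
Here $x''$ is the dot on $E''$. Since $t$ commutes with $E''$, it follows from
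\eqref{eq:t}, \eqref{eq:counit} and (T2) that
\begin{align*}
t(\bar\varphi)
&=E_j''(\eps''b)\circ p\tau_1
-\delta_{ij}\Res\bigl((u-x'')^{-1}E_i''(Bf)\bigr)\circ p\\
&=\Bigl(E_j''\eps''\circ\tau\circ E_i''b
-\delta_{ij}\sum_{r\geq0}x''^r\,E_i''(Bf)_r\Bigr)\circ p.
\end{align*}
Taking adjoints gives $\psi''=\sigma''b-\delta_{ij}\eta''[Bf]$.

\emph{The $r$-th copy of $X$.} Here $j=i$ and $\varphi_n=x_1^r$. So
$\bar\varphi_0=x''^rp$ and $f_{\bar\varphi}=x''^r(u-x'')^{-1}p$. Let $x'$ be the
dot on $E'$. Since $\tau_1x_1^r\tau_1=\sum_{s+s'=r-1}x_1^sx_2^{s'}\tau_1$, (T3)
gives
\[
\bar\varphi_1\tau_1\iota=\sum_{s+s'=r-1}x'^s\,x''^{s'}\,E'p.
\]
By the definition of $B$, we have $t(F_i'x^s\circ\eta',0)=B_{-s-1}$ for
$s\geq0$. Hence
\[
t(\bar\varphi)
=\sum_{s+s'=r-1}B_{-s-1}\,x''^{s'}p+\sum_{s\geq0}B_s\,x''^{r+s}p
=\sum_{s\geq0}(u^rB)_s\,x''^sp.
\]
Summing over $r$ gives $\psi''=\eta''[Bq]$ on $X^{\oplus m}$. Adding the two
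contributions proves (4).
\end{proof}

\subsection{Maps $\tilde\rho_\nu$: isomorphisms}

\begin{thm}\label{thm:action}
The data $(\tE_i,\tF_i,\tilde x,\tilde\tau,\tilde\eta,\tilde\eps)$ satisfy the
inversion relations on $\ES$. So they define actions of $\U$ on $\ES$ and on
$\VW$.
\end{thm}

\begin{proof}
The functors $\tE_j$ and $\tF_i$ are exact. By Lemma \ref{lem:standard}(1), it
is enough to check the relations on $X=\Delta(M)$ as above, and only in degree
$0$. Parts (2) and (3) of Proposition \ref{prop:formulas} deal with the two
mixed terms.

Suppose $j\neq i$. On $E_j'F_i'M$ the map $\tilde\sigma_0$ is
$a\iota=\sigma'$, by part (1). On $E_j''F_i''M$ the map $a$ vanishes because of
biweights, so $\tilde\sigma_0$ is $\sigma''$ by part (4). Both maps are
invertible.

Suppose $j=i$, and let $D^\circ$ be the component of $D$ of biweight
$(\lambda,\mu)$. It is an extension of $F_i'E_i'M$ by $F_i''E_i''M$. As in
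\eqref{eq:Xi}, we must show that the map
\begin{align*}
\tilde\Xi:G^\circ\oplus M_{<-\nu_i}&\to D^\circ\oplus M^\vee,\\
(z,h)&\mapsto\bigl(\omega_0(z,-h_+),\,f(z)-h_-\bigr)
\end{align*}
is bijective. Write $z=(a,f,b)$ as in \eqref{eq:Gcirc}. By part (1), the
composite of $\tilde\Xi$ with the projection to $F_i'E_i'M\oplus M^\vee$ is
\[
\bar\Xi(z,h)=(a,f)-\gamma'(h).
\]
Since $\nu_i=\lambda_i+\mu_i$, multiplication by $B$ is a bijection
$M_{<-\nu_i}\to M_{<-\mu_i}$. The map \eqref{eq:Xi} for $\W$ is bijective, and
it satisfies
\[
\Xi''(b,Bh)=\bigl(\sigma''b-\eta''[Bh],\ \hat\eps''b-(Bh)_-\bigr).
\]

By \eqref{eq:Gcirc} and \eqref{eq:t}, the solutions of $\bar\Xi(z,h)=w$
correspond to the pairs $(b,h)$ with $\hat t(w)=\hat\eps''b-(Bh)_-$. Such pairs
exist because $\Xi''$ is surjective. So $\bar\Xi$ is surjective.

Taking $w=0$, we see that $\ker\bar\Xi$ is identified with the set of pairs
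$(b,h)$ for which the second component of $\Xi''(b,Bh)$ vanishes. For such an
element $f=h_-$, and part (4) applies with $q=-h_+$. It gives
\[
\omega_0(z,-h_+)=\sigma''b-\eta''[Bh],
\]
which is the first component of $\Xi''(b,Bh)$. So $\tilde\Xi$ maps
$\ker\bar\Xi$ bijectively onto $F_i''E_i''M$. Hence $\tilde\Xi$ is bijective.
\end{proof}

\begin{proof}[Proof of part (A) of the main result]
The action is given by Theorem \ref{thm:action}. The filtrations and the exact
sequences are Lemma \ref{lem:standard}(1), \eqref{eq:Eseq} and \eqref{eq:Fseq}.
The map $[X]\mapsto[X_0]$ on $K_0$ is inverse to the one induced by $\Delta$.

The module $(\tE_i^nX)_0$ is filtered by modules $E_i'^rE_i''^sX_0$ with
$r+s=n$, and the same holds for $\tF_i$. An exact tower is zero if it is zero in
degree $0$. This gives the local nilpotence.
\end{proof}

\section{Abelian model}

\subsection{Extensions by standard objects}

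For $X\in\VW$ and a biweight $\kappa$, define functors on $A_\kappa$-modules by
\[
T^\ell_X(M)=\Ext^\ell(X,\Delta(M)).
\]
Since $\Delta$ is exact, they have long exact sequences in $M$.

\begin{lem}\label{lem:T}\leavevmode
\begin{enumerate}
\item $T_X^\ell$ commutes with direct sums and with products.
\item If $\Hom_A(F'^\alpha E''^\alpha X_0,M)=0$ for all $\alpha\geq0$, then
$T_X^\ell(M)=0$ for all $\ell$.
\item If $A_\kappa$ is right Noetherian, then $T_X^\ell(A_\kappa)$ is a finitely
generated right $A_\kappa$-module.
\item If $\g$ has finite type, then $T^\ell_X=0$ on $A_\kappa$-modules for large
$\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:standard}(1), we may assume that $X=\Delta(P)$, with $P$
finitely generated and projective of a single biweight. At most one $\alpha$
contributes to \eqref{eq:ext}. Since $E''^\alpha P$ is projective over $A$, we
obtain Hochschild cohomology:
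\[
T_X^\ell(M)=HH^\ell\bigl(R(\alpha),\Hom_A(E''^\alpha P,E'^\alpha M)\bigr).
\]
This gives (2), by Theorem \ref{thm:Br}. The algebra $R(\alpha)$ is finite over
a central polynomial ring. So it has a resolution by finitely generated
projective bimodules, which gives (1) and (3).

In finite type, $R(\alpha)$ has finite global dimension as a graded algebra; see
\cite[Thm.~4.6]{McN} and \cite[Appendix]{BKM}. (All choices of the $Q_{ij}$ then
differ by rescaling.) Its graded simple modules are absolutely simple
\cite{KL1,KL2}. So every graded simple module over
$R(\alpha)\otimes R(\alpha)^{\mathrm{op}}$ is a tensor product of simple
modules, and has finite projective dimension. The minimal graded bimodule
resolution of $R(\alpha)$ is therefore finite. This gives (4).
\end{proof}

\begin{lem}\label{lem:vanish}
Assume hypothesis \textup{(a)}. Let $X\in\VW$. Suppose that $T_X^\ell$ vanishes
for all $\ell\geq1$ on all modules of second weight $<\mu$. Then $T_X^\ell$
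vanishes for all $\ell\geq2$ on all modules of second weight $\mu$.
\end{lem}

\begin{proof}
Each $A_\kappa$-module $M$ is killed by a power of $E'$. We prove the statement
for the modules killed by $E'^n$, for all $X$ at once, by induction on $n$. The
case $n=0$ is trivial. Suppose that $E'^{n+1}M=0$, and put $M_i=E_i'M$. Theorem
\ref{thm:Br} gives a counit and an exact sequence
\[
0\to L\to\bigoplus_iF_i'M_i\to M\to N\to0.
\]
The counit becomes split surjective after applying $E'$, so $E'N=0$. By
\eqref{eq:ext}, $T_X^\ell(N)=0$ for $\ell\geq1$.

By \eqref{eq:Fseq}, the hypothesis on $X$, and Proposition \ref{prop:F}, we have
\[
T_X^\ell(F_i'M_i)\cong\Ext^\ell(X,\tF_i\Delta(M_i))\cong T^\ell_{\tE_iX}(M_i)
\qquad(\ell\geq2).
\]
The object $\tE_iX$ also satisfies the hypothesis of the lemma, because the
second weights in \eqref{eq:Fseq} do not exceed that of the given module. Since
$E'^nM_i=0$, the displayed groups vanish by induction. Hence
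$T_X^\ell(M)\cong T_X^{\ell+1}(L)$ for $\ell\geq2$.

By the inversion relations, $E_j'F_i'$ is a summand of the sum of $F_i'E_j'$ and
copies of the identity. So $E'^nM_i=0$ implies $E'^{n+1}F_i'M_i=0$. Thus $L$ is
again an $A_\kappa$-module killed by $E'^{n+1}$. Repeating the argument and
using Lemma \ref{lem:T}(4), we get $T_X^\ell(M)=0$.
\end{proof}

\subsection{Projective objects}

Assume hypothesis (a) or (b). Let $P$ be a finitely generated projective module
of biweight $\kappa_0=(\lambda,\mu)$. Let $\mathcal{P}(P)$ be the class of
summands of finite direct sums of the following modules:
\begin{itemize}
\item in case (a), the modules $F'^\alpha E''^\alpha P$ with $\alpha>0$;
\item in case (b), the modules $A_{\lambda-\alpha,\mu+\alpha}$ with $\alpha>0$.
\end{itemize}
In both cases only finitely many biweights occur in $\mathcal{P}(P)$. If
$P'\in\mathcal{P}(P)$ has a single biweight, then
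$\mathcal{P}(P')\subset\mathcal{P}(P)$.

\begin{prop}\label{prop:cover}
There is an exact sequence $0\to X'\to\Pi(P)\to\Delta(P)\to0$ in $\VW$ such that
$\Pi(P)$ is a projective object and $X_0'\in\mathcal{P}(P)$.
\end{prop}

\begin{proof}
List the biweights $\kappa_1,\dots,\kappa_r$ of $\mathcal{P}(P)$ in an order
compatible with increasing second weight. Starting from $X^0=\Delta(P)$, we
construct extensions
\[
0\to\Delta(P_s)\to X^s\to X^{s-1}\to0,
\]
where $P_s\in\mathcal{P}(P)$ has biweight $\kappa_s$. We require the following
at every biweight $\kappa\notin\{\kappa_{s+1},\dots,\kappa_r\}$:
\begin{itemize}
\item in case (a), $T^\ell_{X^s}=0$ on $A_\kappa$-modules for all $\ell\geq1$;
\item in case (b), $T^1_{X^s}(A_\kappa)=0$.
\end{itemize}
By \eqref{eq:ext} and Lemma \ref{lem:T}(2), this holds for $X^0$. Again by
these two results, the passage from $X^{s-1}$ to $X^s$ preserves the condition
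at every biweight where it was already required. So we only need to achieve it
at $\kappa=\kappa_s$.

Let $T=T^1_{X^{s-1}}$ at this biweight. An element $\xi\in T(P_s)$ defines an
extension $X^s$. By \eqref{eq:ext}, $T^1_{X^s}(M)$ is the cokernel of
\begin{equation}\label{eq:conn}
\Hom_A(P_s,M)\to T(M),\qquad g\mapsto T(g)\xi,
\end{equation}
and $T^\ell_{X^s}(M)=T^\ell_{X^{s-1}}(M)$ for $\ell\geq2$.

In case (b), $T(A_\kappa)$ is finitely generated by Lemma \ref{lem:T}(3). Take
$P_s$ free, and take $\xi$ to be a tuple of generators. Then \eqref{eq:conn} is
surjective for $M=A_\kappa$.

In case (a), Lemma \ref{lem:vanish} shows that $T^\ell_{X^{s-1}}$ vanishes at
$\kappa$ for $\ell\geq2$. So $T$ is right exact. It commutes with sums, so
$T=N\otimes_{A_\kappa}-$ with $N=T(A_\kappa)$. It commutes with products, so $N$
is finitely generated.

Let $\mathfrak{a}\subset A_\kappa$ be the trace ideal of $\mathcal{P}(P)$, that
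is, the sum of the images of all maps $P'\to A_\kappa$ with
$P'\in\mathcal{P}(P)$. No such $P'$ has a nonzero map to
$A_\kappa/\mathfrak{a}$. By Lemma \ref{lem:T}(2),
$N/N\mathfrak{a}=T(A_\kappa/\mathfrak{a})=0$. Hence $N$ is generated by finitely
many elements $T(g')\xi'$, where $g':P'\to A_\kappa$, $\xi'\in T(P')$, and
$P'\in\mathcal{P}(P)$ has biweight $\kappa$. Let $P_s$ be the direct sum of
these $P'$, and let $\xi$ be the sum of the $\xi'$. Then \eqref{eq:conn} is
surjective for $M=A_\kappa$. Both sides are right exact and commute with sums,
so it is surjective for all $M$.

Put $\Pi(P)=X^r$. Then $\Ext^1(\Pi(P),\Delta(P'))=0$ for every finitely
generated projective $P'$. By Lemma \ref{lem:standard}(1), $\Pi(P)$ is
projective in $\VW$.
\end{proof}

\begin{proof}[Proof of part (B) of the main result]
By Proposition \ref{prop:cover}, Lemma \ref{lem:standard}(1) and the horseshoe
lemma, every object of $\VW$ is an admissible quotient of a finite sum of
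objects $\Pi(A_\kappa)$. Put
\[
C=\Bigl(\bigoplus_{\kappa,\kappa'}
\Hom\bigl(\Pi(A_\kappa),\Pi(A_{\kappa'})\bigr)\Bigr)^{\mathrm{op}}.
\]
The projective objects of $\VW$ then form a category equivalent to
$C\text{-proj}$.

By Theorems \ref{thm:action} and \ref{thm:Br}, each of $\tE_i$ and $\tF_i$ is
left adjoint to an exact functor. So they preserve projectives, and $\U$ acts on
$C\text{-proj}$. Additive endofunctors of $C\text{-proj}$ are given by
bimodules, and natural transformations by bimodule maps. The action therefore
extends to $C\text{-Mod}$. The bimodule $\tF_i$ is the left dual of $\tE_i$,
because it gives the right adjoint.

Every $\Delta(P)$ has a finite projective resolution. This follows from
Proposition \ref{prop:cover}, by induction on the number of biweights in
$\mathcal{P}(P)$. So every object of $\VW$ has one, and
$K_0(C\text{-proj})\cong K_0(\VW)\cong K_0(A\text{-proj})$.
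\end{proof}

\begin{rem}
In case (a), the proof shows that $\Ext^\ell(\Pi(P),X)=0$ for all $\ell\geq1$
and all $X\in\ES$. So \eqref{eq:ext} also computes the extensions between the
$C$-modules $\Delta(P)$. For example, let $\g=\mathfrak{sl}_2$, and let both
factors be given by $k\times k$ with $E=k$ and $x=0$. This case is outside the
scope of \cite{Mc1}. The groups between the two standard modules of weight $0$
are $\Ext^*_{k[x]}(k,k)$ in one direction and zero in the other, just as for the
two Verma modules in the principal block of category $\mathcal{O}$.
\end{rem}

\section{Comparison with $\mathcal{L}(1)\circledast\W$}

Let $\g=\mathfrak{sl}_2$ and $\V=\mathcal{L}(1)$. So $A'=k[y]_{-1}\times
k[y]_{+1}$, and $E'=k[y]$ raises the weight from $-1$ to $+1$, with $x=y$. Write
$E$ for $E''$, assume that $E^n$ is free over $k[x_1,\dots,x_n]$, and put
$y_r=x_r-y$. A module is a pair $(M_1,M_2)$ of $A''[y]$-modules, of first
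weights $-1$ and $+1$, and $E'(M_1,M_2)=(0,M_1)$. We work one total weight at a
time and suppress it.

\subsection{McMillan's model}

The following is recalled in \cite[\S2.6]{Mc2}. McMillan works with complexes
$Y$ over a triangular matrix algebra, which have a top row $Y^t$ and a bottom
row $Y^b$. A complex of bimodules $\mathsf{E}$ (his $E'$) acts on them. The rows
of $\mathsf{E}Y$ are the cocones of maps
\[
E[y]\otimes Y^t\to\bigl(E[y]/y_1E[y]\bigr)\otimes Y^t,\qquad
E[y]\otimes Y^b\to Y^t.
\]
Let $\mathsf{X}_1$ have rows $A''[y]$ and $0$, and put
$\mathsf{X}_2=\mathsf{E}\mathsf{X}_1$. Let $\mathcal{X}$ be the category of
summands of finite sums of these two objects in the derived category. His
algebra is $\End(\mathsf{X}_1\oplus\mathsf{X}_2)^{\mathrm{op}}$, so
$\mathcal{X}$ is its category of finitely generated projectives. His bimodule
acts on $\mathcal{X}$ as $\mathsf{E}$.

For $Y\in\mathcal{X}$, put $\Phi Y=(H^0(Y^t),H^1(Y^b))$. The rows have no other
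cohomology. So the two cocones give a natural exact sequence
\begin{equation}\label{eq:Mcseq}
0\to E'\Phi Y\xrightarrow{\iota}\Phi\mathsf{E}Y\xrightarrow{p}E''\Phi Y\to0.
\end{equation}
On the first component, $p$ is division by $x-y$.

We have $\Phi\mathsf{E}^n\mathsf{X}_1=(y_1\cdots y_nE^n[y],\Gamma_n)$. Here
$\Gamma_0=0$, and for $n=1,2,3$ the module $\Gamma_n$ is obtained from
McMillan's model for $G_n=\Hom(\mathsf{X}_2,\mathsf{E}^n\mathsf{X}_1)$ by
forgetting the last coordinate. Thus $\Gamma_1=A''[y]$,
\[
\Gamma_2=\{(e_1,e_2)\in E[y]^{\oplus2}:e_1-e_2\in y_1E[y]\},
\]
and $\Gamma_3$ consists of certain triples $(e_1,e_2,e_3)$ in $E^2[y]$ with
$e_1-e_2\in y_2E^2[y]$. In these coordinates (cf.~\cite[\S5.1.1]{Mc2}),
\[
\iota(v)=(v,0,\dots,0),\qquad p(e_1,\dots,e_n)=(e_2,\dots,e_n).
\]

On the first component, his $\tilde x$ and $\tilde\tau$ act by $x$ and $\tau$ on
the outermost factors. On $\Gamma_1$, $\tilde x$ acts by $y$. The remaining
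formulas are
\begin{gather*}
\tilde x(e_1,e_2)=(ye_1,xe_2),\\
\tilde\tau(e_1,e_2)=(e',e'),\qquad e'=y_1^{-1}(e_1-e_2),\\
\tilde\tau(e_1,e_2,e_3)=(e',e',\tau e_3),\qquad e'=y_2^{-1}(e_1-e_2).
\end{gather*}

Finally, $\Hom(\mathsf{X}_1,Y)$ is the first component of $\Phi Y$. The space
$\Hom(\mathsf{X}_2,\mathsf{X}_1)$ is $\Hom_{A''[y]}(E[y],A''[y])$. The space
$\End(\mathsf{X}_2)$ consists of the pairs
$(\theta,\phi)\in A''[y]\times\End_{A''[y]}(E[y])$ such that
$\phi(e)-e\theta\in y_1E[y]$ for all $e$. The functor $\Phi$ keeps $\theta$ and
restricts the maps on $E[y]$ to $y_1E[y]$. So $\Phi$ is faithful.

\subsection{The equivalence}

\begin{proof}[Proof of part (C) of the main result]
For $Y\in\mathcal{X}$, put $N(Y)_n=\Phi\mathsf{E}^nY$. Let $R_n$ act through
McMillan's $\tilde x$ and $\tilde\tau$, and take $\iota$ and $p$ from
\eqref{eq:Mcseq}. These maps are $R_n$-linear by naturality. The remaining
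axioms are identities between natural transformations on $\mathcal{X}$, so it is
enough to check them on $\mathsf{X}_1$ and $\mathsf{X}_2$.

The formulas for $\tilde x$ give (T1). The condition (T2) for $\iota$ is empty,
since $E'^2=0$. The map $E''p\circ p$ is division by a symmetric polynomial on
the first component. It is zero on $\Gamma_2$, and it sends $(e_1,e_2,e_3)$ to
$e_3$ on $\Gamma_3$. This gives (T2) for $p$. For (T3), we have
\[
p\tilde\tau\iota(v)=y_1^{-1}v\ \text{ on }\mathsf{X}_1,\qquad
p\tilde\tau\iota(v)=(y_2^{-1}v,0)\ \text{ on }\mathsf{X}_2,
\]
and in both cases this equals $E''\iota(pv)$.

So $N:\mathcal{X}\to\VW$ is a functor. By construction it commutes strictly with
$\tE$, $\tilde x$ and $\tilde\tau$. It is faithful because $\Phi$ is.

By Lemma \ref{lem:standard}(1), $P_1=N(\mathsf{X}_1)$ is $\Delta(A''[y],0)$. By
\eqref{eq:ext}, $P_1$ is projective, and $\Hom(P_1,X)$ is the first component of
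$X_0$. So $N$ is bijective on morphisms out of $\mathsf{X}_1$. The object
$P_2=N(\mathsf{X}_2)=\tE P_1$ is also projective, and it maps onto
$\Delta(0,A''[y])$ by \eqref{eq:Eseq}. Hence $P_1\oplus P_2$ is a projective
generator. It remains to show that $N$ is surjective on morphisms out of
$\mathsf{X}_2$.

By \eqref{eq:ext}, $\Hom(\Delta(0,A''[y]),P_1)$ is the kernel of $x-y$ on
$\Hom_{A''}(E,A'')[y]$, which is zero. By Lemma \ref{lem:standard}(1), it
follows that a morphism in $\VW$ is determined by its degree $0$ part.

Consider a morphism $P_2\to P_1$. In degree $0$ it is a map
$g:y_1E[y]\to A''[y]$. In degree $1$ it gives a map $g_1:\Gamma_2\to A''[y]$
with $g_1(v,0)=g(v)$ and $g_1\tilde x=yg_1$. Since
$(0,y_1e)=(\tilde x-y)(e,e)$, we have $g_1(0,y_1e)=0$. So $g$ is the restriction
of the map $e\mapsto g_1(e,e)$ on $E[y]$. Hence the morphism comes from
$\Hom(\mathsf{X}_2,\mathsf{X}_1)$.

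Consider next an endomorphism of $P_2$, with degree $0$ part $(g,\theta)$. In
degree $1$ it gives an endomorphism $g_1$ of $\Gamma_2$ that commutes with
$\tilde x$. Compatibility with $\iota$ and $p$ shows that $g_1(v,0)=(gv,0)$ and
$g_1(e,e)=(\phi(e),e\theta)$ for some $\phi$. Since this pair lies in
$\Gamma_2$, we have $(\theta,\phi)\in\End(\mathsf{X}_2)$. The first coordinate
of $g_1(0,y_1e)=(\tilde x-y)g_1(e,e)$ is zero, so $g$ is the restriction of
$\phi$. Hence the endomorphism is $N(\theta,\phi)$.

Thus $N$ is an equivalence from $\mathcal{X}$ to the category of projective
objects of $\VW$, and it intertwines $\tE$, $\tilde x$ and $\tilde\tau$. With
the generator $P_1\oplus P_2$, the algebra $C$ is McMillan's.
\end{proof}

\begin{thebibliography}{BSW2}

\bibitem[Ag]{Ag} M.~Aganagic, \emph{Knot categorification from mirror symmetry,
Part III: String theory origin}, arXiv:2611.38377.

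\bibitem[BFK]{BFK} J.~Bernstein, I.~Frenkel and M.~Khovanov, \emph{A
categorification of the Temperley--Lieb algebra and Schur quotients of
$U(\mathfrak{sl}_2)$ via projective and Zuckerman functors}, Selecta Math.
\textbf{5} (1999).

\bibitem[Br]{Br} J.~Brundan, \emph{On the definition of Kac--Moody
$2$-category}, Math. Ann. \textbf{364} (2016); arXiv:1501.00350.

\bibitem[BKM]{BKM} J.~Brundan, A.~Kleshchev and P.~McNamara, \emph{Homological
properties of finite type Khovanov--Lauda--Rouquier algebras}, Duke Math. J.
\textbf{163} (2014); arXiv:1210.6900.

\bibitem[BSW1]{BSW1} J.~Brundan, A.~Savage and B.~Webster, \emph{The degenerate
Heisenberg category and its Grothendieck ring}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{56} (2023).

\bibitem[BSW2]{BSW2} J.~Brundan, A.~Savage and B.~Webster, \emph{Heisenberg and
Kac--Moody categorification}, Selecta Math. \textbf{26} (2020).

\bibitem[BWW]{BWW} J.~Brundan, W.~Wang and B.~Webster, \emph{Categorification of
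quasi-split iquantum groups}, arXiv:2505.22929.

\bibitem[CR]{CR} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for
symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math.
\textbf{167} (2008).

\bibitem[CF]{CF} L.~Crane and I.~Frenkel, \emph{Four-dimensional topological
quantum field theory, Hopf categories, and the canonical bases}, J. Math. Phys.
\textbf{35} (1994).

\bibitem[DR]{DR} V.~Dlab and C.~M.~Ringel, \emph{The module theoretical approach
to quasi-hereditary algebras}, London Math. Soc. Lecture Note Ser. \textbf{168}
(1992).

\bibitem[ER]{ER} M.~Ebert and R.~Rouquier, \emph{Higher tensor product for
$\mathfrak{sl}_2$ and Webster algebras}, preprint (2025).

\bibitem[FKS]{FKS} I.~Frenkel, M.~Khovanov and C.~Stroppel, \emph{A
categorification of finite-dimensional irreducible representations of quantum
$\mathfrak{sl}_2$ and their tensor products}, Selecta Math. \textbf{12} (2006).

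\bibitem[KK]{KK} S.-J.~Kang and M.~Kashiwara, \emph{Categorification of highest
weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math.
\textbf{190} (2012).

\bibitem[KL1]{KL1} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to
categorification of quantum groups I}, Represent. Theory \textbf{13} (2009).

\bibitem[KL2]{KL2} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to
categorification of quantum groups II}, Trans. Amer. Math. Soc. \textbf{363}
(2011).

\bibitem[KL3]{KL3} M.~Khovanov and A.~Lauda, \emph{A categorification of quantum
$\mathfrak{sl}(n)$}, Quantum Topol. \textbf{1} (2010).

\bibitem[LV]{LV} A.~Lauda and M.~Vazirani, \emph{Crystals from categorified
quantum groups}, Adv. Math. \textbf{228} (2011).

\bibitem[LW]{LW} I.~Losev and B.~Webster, \emph{On uniqueness of tensor products
of irreducible categorifications}, Selecta Math. \textbf{21} (2015).

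\bibitem[MR]{MR} A.~Manion and R.~Rouquier, \emph{Higher representations and
cornered Heegaard Floer homology}, preprint (2020).

\bibitem[Mc1]{Mc1} M.~McMillan, \emph{A tensor $2$-product of
$2$-representations of $\mathfrak{sl}_2^+$}, arXiv:2209.06782.

\bibitem[Mc2]{Mc2} M.~McMillan, \emph{Tensor $2$-product for $\mathfrak{sl}_2$:
Extensions to the negative half}, J. Algebra \textbf{651} (2024), 119--186.

\bibitem[McN]{McN} P.~McNamara, \emph{Finite dimensional representations of
Khovanov--Lauda--Rouquier algebras I: Finite type}, J. Reine Angew. Math.
\textbf{707} (2015); arXiv:1207.5860.

\bibitem[MT]{MT} V.~Miemietz and F.~Torzewska, \emph{Tensor products of
$2$-representations}, arXiv:2610.38460.

\bibitem[Ro]{Ro} R.~Rouquier, \emph{$2$-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem[We]{We} B.~Webster, \emph{Knot invariants and higher representation
theory}, Mem. Amer. Math. Soc. \textbf{250} (2017).

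\end{thebibliography}

\end{document}
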